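\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Hb}{\overline{\mathbb{H}}{}^n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sullivan's rigidity theorem fails in higher dimensions]{Finitely generated Kleinian groups of the first kind need not be quasiconformally rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{30F40, 22E40, 57M50, 30C65}
\keywords{Kleinian groups, quasiconformal rigidity, limit sets, virtual retractions}

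\begin{abstract}
Sullivan proved that a finitely generated discrete group of isometries of $\HH^3$ whose limit set is the whole sphere has no nontrivial quasiconformal deformation. We show that this fails in $\HH^n$ for every $n\geq 6$. The free product of a closed surface group with $\ZZ$ has a real analytic arc of discrete faithful representations, all with full limit set, which are quasiconformally conjugate but pairwise nonconjugate. As a consequence, there are uncountably many complete hyperbolic $n$-manifolds with finitely generated fundamental group and empty conformal boundary which are pairwise nonisometric and bi-Lipschitz homeomorphic, with constant as close to $1$ as we like.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Kleinian group} is a discrete subgroup $\Gamma$ of $SO_0(n,1)=\mathrm{Isom}_+(\HH^n)$, and it is \emph{of the first kind} if its limit set is the whole sphere $S^{n-1}$. Such a group is \emph{quasiconformally rigid} if every quasiconformal homeomorphism $f$ of $S^{n-1}$ with $f\Gamma f^{-1}<SO_0(n,1)$ is a M\"obius transformation.

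For $n\geq 3$, several classes of groups are known to be rigid: cocompact lattices (Mostow \cite{Mo}), groups acting conservatively on $S^{n-1}$ (Sullivan \cite{Su}), and groups whose quotient has injectivity radius bounded above (McMullen \cite[Chapter 2]{Mc}). For $n=3$ much more is true. Sullivan's rigidity theorem \cite{Su} says that \emph{every finitely generated Kleinian group of the first kind is quasiconformally rigid}. Finite generation is needed here. Infinitely generated nonrigid groups exist in all dimensions, for instance the reflection groups of the nonrigid Schottky sets of Bonk, Kleiner and Merenkov \cite{BKM}; see also \cite{Ap}.

Sullivan's use of finite generation depends on the measurable Riemann mapping theorem, which is available only on $S^2$. Some other properties of finitely generated groups in dimension $3$ are known to fail in higher dimensions, among them Ahlfors' finiteness theorem and finite presentability (\cite{KP}, \cite{BM}), and the existence of Cannon--Thurston maps (\cite{Ra}). We refer to \cite{Ka} for a survey. The groups in \cite{KP}, \cite{BM} and \cite{Ra} are subgroups of geometrically finite groups, and they do not decide the rigidity question. To our knowledge it has been open in every dimension $n\geq 4$. We answer it for all $n\geq 6$.

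\begin{theorem}\label{main}
Let $n\geq 6$ and $\mu>1$. There are a closed surface group $A$, a number $\eps>0$, and representations $\rho_\tau:A*\ZZ\to SO_0(n,1)$ depending real analytically on $\tau\in[0,\eps]$, such that the following hold.
\begin{enumerate}
\item Each $\rho_\tau$ is discrete and faithful, with limit set $S^{n-1}$.
\item Each $\rho_\tau$ is conjugate to $\rho_0$ by a $\mu$-quasiconformal homeomorphism of $S^{n-1}$.
\item No two of the $\rho_\tau$ are conjugate by a M\"obius transformation.
\end{enumerate}
\end{theorem}

So rigidity fails even locally, and for a group with a finite $2$-dimensional classifying space. Our method does not reach $n=4,5$. In terms of manifolds, the theorem has the following consequence.

\begin{corollary}\label{manifolds}
For every $n\geq 6$ and $C>1$, there are uncountably many pairwise nonisometric complete hyperbolic $n$-manifolds, each equal to its convex core and with finitely presented fundamental group, any two of which are $C$-bi-Lipschitz homeomorphic.
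\end{corollary}

\begin{corollary}\label{structure}
For every $n\geq 6$, some finitely generated Kleinian group of the first kind in $SO_0(n,1)$ preserves a bounded measurable conformal structure on $S^{n-1}$ other than the standard one.
\end{corollary}

The representations have a simple form. The group $A$ is a fiber subgroup of a closed hyperbolic $3$-manifold group. It acts on a copy $\Pi$ of $\HH^3$ in $\HH^n$, and the parameter $\tau$ only changes how it rotates the normal directions. The generator of $\ZZ$ does not depend on $\tau$. It moves $\Pi$ to a copy that meets $\Pi$ orthogonally along a geodesic $b$, and all the work is in the choice of $b$. We choose it by successive approximation, enlarging the limit set at each stage. Two difficulties have to be overcome.

The first is that finitely many generators must make infinitely many choices. We store the choices in the path that $b$ follows through the noncompact manifold $\Pi/A$. Changing a distant part of this path hardly moves the generators, but it can create a long chain of small $2$-spheres in the limit set, running along any prescribed arc in the domain of discontinuity. The normal holonomy along $b$ steers the chain, and it can do so for all values of $\tau$ at once. To prescribe this holonomy we extend a homomorphism from a geometrically finite subgroup by a virtual retraction, as Sun does for characters in \cite[Section 3]{Sun}. Pasting fiber subgroups together to obtain exotic Kleinian groups goes back to \cite{KP}.

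The second is that the dilatation must not accumulate over infinitely many stages. Before inserting a chain along an arc, we make the conjugacies infinitesimally conformal along that arc, which can be done without exceeding a given bound on the dilatation.

Section \ref{prelim} contains notation and standard tools. In Section \ref{chains} we construct chains of $3$-planes that can be steered. In Section \ref{itineraries} we show that the choice of $b$ can produce any such chain. Section \ref{construction} carries out the induction and proves Theorem \ref{main}. The corollaries are proved in Section \ref{corollaries}, and Section \ref{questions} lists some questions.

\section{Preliminaries}\label{prelim}

Throughout, $n\geq 6$ and $\mu>1$ are fixed, $m=n-3$ and $G=SO_0(n,1)$. Dilatation means maximal dilatation in the sense of \cite{Va}.

\subsection{Sheets}

Let $e_0,\dots,e_n$ be an orthonormal basis of $\RR^{n,1}$ with $e_0$ timelike. Let $\Hb=\HH^n\cup S^{n-1}$ and $o=[e_0]$. Let $L_2=SO_0(2,1)$ and $L=SO_0(3,1)$ act on the first three and the first four coordinates. Let $K=SO(m)$ act on $W_0=\spn(e_4,\dots,e_n)$. It commutes with $L$. Its Lie algebra satisfies $[\mathfrak k,\mathfrak k]=\mathfrak k$, and we give it a bi-invariant metric.

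Let $\Pi=Lo\cong\HH^3$ and $\Sigma=\partial\Pi$, and let $\pi:\Hb\setminus\Sigma\to\Pi$ be the orthogonal projection. The space $\Hb\setminus\Sigma$ is conformally the product of $\Pi$ with a closed $m$-dimensional hemisphere, on which $K$ acts by rotations. A \emph{sheet} is a translate $g\Pi$, with its projection $g\pi g^{-1}$.

Let $T_t\in L_2$ be the translations along the geodesic $\ell(t)=[\cosh t\,e_0+\sinh t\,e_1]$. Let $\sigma\in G$ interchange $e_2$ with $e_4$ and $e_3$ with $e_5$. Then $\sigma$ commutes with $T_t$, and $\Pi\cap\sigma\Pi=\ell$. For $\xi\in\Hb\setminus\partial\ell$, define the \emph{time} $t(\xi)$ by $\tanh t=\xi_1/\xi_0$. Put $d(\xi)=\dist(\pi\xi,\ell)$ and $d'(\xi)=d(\sigma\xi)$, with $d=\infty$ on $\Sigma$. Then
\[
\tanh^2d+\tanh^2d'=\frac{\xi_2^2+\xi_3^2+\xi_4^2+\xi_5^2}{\xi_0^2-\xi_1^2}\leq 1 .
\]
Since $\tanh^2 1>1/2$, it follows that
\begin{equation}\label{apart}
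\min\{d(\xi),d'(\xi)\}<1 .
\end{equation}
The \emph{neck} is $V=\{d\leq 2,\ d'\leq 2\}$. The flow $T_t$ acts cocompactly on it. By \eqref{apart} it has two disjoint faces, which are the whole sets $\{d=2\}$ and $\{d'=2\}$.

\subsection{Developing maps}

Let $N$ be a smooth $n$-manifold with boundary, and let $\hat N\to N$ be a regular cover with deck group $H$. A \emph{developing map} for $\rho:H\to G$ is a $\rho$-equivariant immersion $\hat N\to\Hb$ taking interior to interior and boundary to boundary. It makes the interior of $N$ hyperbolic, with $\partial N$ at infinity. Families indexed by $\tau\in[0,\eps]$ are always continuous in the $C^\infty$ topology on compact sets, and convergence of families is uniform in $\tau$.

The first lemma is the relative form of the Ehresmann--Thurston principle; see \cite[Theorem I.1.7.1]{CEG}.

\begin{lemma}\label{holonomy}
Let $F_\tau$ be developing maps for $\rho_\tau$, let $\rho^k_\tau\to\rho_\tau$, and let $E_0\subset E\subset N$ be compact. Suppose that developing maps $F_\tau^k$ for $\rho^k_\tau$ are given over a neighborhood of $E_0$ and converge to $F_\tau$. Then for large $k$ they extend, from a smaller neighborhood of $E_0$, to developing maps over a neighborhood of $E$ that converge to $F_\tau$.
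\end{lemma}

\begin{proof}
Cover $E$ by finitely many small simply connected charts and extend over one at a time. In a new chart, interpolate between the map already defined and a fixed branch of $F_\tau$, using a cutoff function and half-space coordinates in the target. Being an immersion is an open condition.
\end{proof}

The second lemma is an instance of the usual logarithmic cutoff. We use the closed upper half-space, with boundary $\RR^{n-1}$.

\begin{lemma}\label{straighten}
Let $\alpha\subset\RR^{n-1}$ be a smooth embedded arc. Let $F_\tau$ be a family of orientation preserving immersions from a neighborhood of $\alpha$ in the half-space to the half-space, preserving boundary and interior, with dilatation less than $\mu$ on the boundary. Keeping these properties, we can modify $F_\tau$ in an arbitrarily small neighborhood of $\alpha$ so that $DF_\tau$ is a similarity along any given compact subarc of the interior of $\alpha$. No change is made near subarcs along which $DF_\tau$ is already a similarity.
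\end{lemma}

\begin{proof}
We omit $\tau$, since all formulas are continuous in it. Write the restriction of $DF(\alpha(t))$ to $\RR^{n-1}$ as $OP$, with $O$ a rotation and $P$ positive definite. For $s\in[0,1]$ the vectors $OP^{1-s}\alpha'(t)$ and $OP\alpha'(t)$ make an acute angle. Compose $OP^{1-s}$ with the smallest rotation and the scaling that take the first vector to the second. The resulting map has no larger dilatation than $OP$, and it is a similarity for $s=1$. Extend it to a linear map $M(s,t)$ of the half-space, by interpolating the last column linearly between that of $DF(\alpha(t))$ and that of the similarity. Then $M(0,t)=DF(\alpha(t))$, and $M(s,t)\alpha'(t)$ is independent of $s$.

For $\xi$ near $\alpha$, let $\alpha(t)$ be the nearest point and let $r=|\xi-\alpha(t)|$. Choose $\psi(t)\in[0,1]$ equal to $1$ on the given subarc and to $0$ near the ends. Choose $\theta(r)\in[0,1]$ equal to $1$ near $0$ and to $0$ for $r\geq r_0$, with $|r\theta'(r)|\leq r_0$. This is possible because $\int_0 dr/r$ diverges. The map
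\[
F(\xi)+\bigl(M(\psi(t)\theta(r),t)-M(0,t)\bigr)(\xi-\alpha(t))
\]
has derivative $M(\psi\theta,t)+O(r_0)$ where $r\leq r_0$, and exactly $M(\psi,t)$ on $\alpha$. Take $r_0$ small.
\end{proof}

\subsection{Virtual fibering and virtual retractions}

We use the following consequences of Agol's theorem \cite{Ag}. For the second, see also \cite{HW} and \cite{CDW}.

\begin{theorem}\label{agol}
Every closed hyperbolic $3$-manifold has a finite cover that fibers over the circle. Every convex cocompact subgroup of its fundamental group is separable, and is a retract of a finite index subgroup.
\end{theorem}

\subsection{Limits}\label{limits}

An algebraic limit of discrete faithful nonelementary representations of a finitely generated group into $G$ is discrete and faithful (\cite{Wi}; see also \cite{Ka}). The $\mu$-quasiconformal homeomorphisms of $S^{n-1}$ fixing three given points form a compact set (\cite{Va}). A bi-Lipschitz homeomorphism of $\HH^n$ extends to a quasiconformal homeomorphism of $S^{n-1}$ (\cite{Mo}).

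\section{Chains of sheets}\label{chains}

In this section we construct a chain of sheets that runs along a horosphere and can be steered by normal rotations alone.

Let $\iota=\mathrm{diag}(1,-1,-1)\in L_2$, and let $T'_\theta$ be the translations in the $(e_0,e_2)$-plane. Fix a small $\theta>0$ and put
\[
h=T_\theta T'_\theta\iota,\qquad x_0=\sigma h .
\]
The lines $\ell$ and $h\ell$ have disjoint closures, and $\dist(o,ho)<1$. The element $x_0$ preserves the $3$-plane spanned by $e_0,e_1,e_2,e_4$. For $\theta=0$ it fixes $o$, and its derivative on this plane has eigenvalues $-1,\pm i$. So the fixed point persists, and $x_0$ is elliptic.

Let $x=\sigma h'$, with $h'\in L_2$ equal or close to $h$. Given $g_0\in G$ and \emph{controls} $\kappa_j\in K$, the associated \emph{chain} is
\[
g_j=g_{j-1}x\kappa_j,\qquad \Pi_j=g_j\Pi,\qquad \Sigma_j=g_j\Sigma,\qquad o_j=g_jo .
\]
Consecutive sheets meet in the line $\ell_j=g_{j-1}\ell=\Pi_{j-1}\cap\Pi_j$. We write $\pi_j$ for the projection to $\Pi_j$.

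\subsection{A periodic chain}

\begin{lemma}\label{periodic}
There are $q\geq 1$ and $\kappa^0\in K^q$ with the following properties.
\begin{enumerate}
\item The map $K^q\to G$, $\kappa\mapsto x_0\kappa_1\cdots x_0\kappa_q$, is a submersion at $\kappa^0$.
\item Its value $p$ at $\kappa^0$ is a nontrivial unipotent element.
\item In the bi-infinite chain with $x=x_0$, $g_0=1$ and periodic controls $\kappa^0$, we have $\Sigma_i\cap\Sigma_j=\emptyset$ whenever $|i-j|\geq 2$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Submersive words.} Let $\mathcal S$ be the semigroup generated by $x_0K$, and let $\mathfrak h$ be the span of the $\Ad(g)\mathfrak k$ for $g\in\mathcal S$. It is invariant under each $\Ad(x_0\kappa)$, hence under $\Ad(x_0)^{\pm1}$ and $\Ad(K)$. So it contains $\mathfrak k$ and is a subalgebra.

Identify the Lie algebra of $G$ with $\Lambda^2\RR^{n,1}$, so that $\mathfrak k=\Lambda^2W_0$. Suppose that $e_6\in W$ and $\Lambda^2W\subset\mathfrak h$. Since $x_0$ fixes $e_6$, and $[e_6\wedge v,e_6\wedge v']=\pm v\wedge v'$ for $v,v'\perp e_6$, we get $\Lambda^2(W+x_0W)\subset\mathfrak h$. Put $e'=T_\theta e_0$. Then
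\[
he_2=-(\sinh\theta\,e'+\cosh\theta\,e_2),
\]
and the component of $he'$ in $\spn(e_0,e_1)$ is $T_\theta(\cosh^2\theta\,e_0-\sinh\theta\,e_1)$, which is independent of $e'$. Starting from $W_0$, we therefore obtain $\spn(e_2,\dots,e_n)$, then $\spn(e',e_2,\dots,e_n)$, and then $\RR^{n,1}$. So $\mathfrak h$ is the whole Lie algebra.

The image of the differential of a product map is, after right translation, $\sum_j\Ad(g_j)\mathfrak k$. Take a word for which this space has maximal dimension. Appending another word cannot enlarge it, so it contains a conjugate of $\mathfrak h$. This word is thus submersive, and $\mathcal S$ has interior. Since $x_0$ is elliptic and $K$ is compact, the closure of $\mathcal S$ is a group, and so it is $G$. A dense subsemigroup with interior is the whole group. Hence some word that begins with three submersive blocks satisfies (1) and (2).

\emph{Disjointness for generic controls.} Fix $i$. We claim that, for almost all controls, $\Sigma_i\cap\Sigma_j=\emptyset$ for $j\geq i+2$. For $j=i+2$ this always holds, because the two spheres project in $\Pi_{i+1}$ to lines with disjoint closures.

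Let $V_j=g_j\RR^{3,1}$ and $P_j=g_{j-1}\spn(e_2,e_3)$. Then $V_j\subset P_j^\perp$, and $P_j$ does not depend on $\kappa_{j-1}$. We first show that generically
\[
(a_j)\quad\dim V_i\cap V_j\leq 2\quad (j\geq i+1),\qquad\qquad (b_j)\quad \dim V_i\cap P_j^\perp\leq 2\quad(j\geq i+3).
\]
Clearly $(a_{i+1})$ holds, and $(b_j)$ implies $(a_j)$. In the frame $g_{i+1}$, each of $V_i$ and $V_{i+2}$ is the sum of a $2$-plane in $\RR^{3,1}$ and a $2$-plane in $W_0$. The first two planes are distinct, and generically so are the second two. This gives $(a_{i+2})$.

Now assume $(a_{j-2})$. In the frame $g_{j-3}x_0$ we have $V_{j-2}=\RR^{3,1}$ and
\[
P_j=\spn(\sinh\theta\,e'+\cosh\theta\,\kappa_{j-2}e_4,\ \kappa_{j-2}e_5).
\]
The projection of $V_i$ to $W_0$ has rank at least $2$. So some orthonormal vectors $n_1,n_2\in W_0$ define independent functionals on $V_i$. For at least one sign, so do $\sinh\theta\,e'\pm\cosh\theta\,n_1$ and $n_2$. Hence $(b_j)$ holds for some $\kappa_{j-2}$, and by analyticity for almost every one.

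For $j\geq i+3$, property $(b_j)$ says that $\Sigma_i$ meets the sphere of $P_j^\perp$ in at most two points. These do not depend on $\kappa_{j-1}$, and by induction they are not in $\Sigma_{j-1}$. The set $\Sigma_j\setminus\Sigma_{j-1}$ is $\ell_j\times S^1\subset\Pi_{j-1}\times S^{m-1}$, where the great circle $S^1$ is rotated by $\kappa_{j-1}$. Since $m\geq3$, it misses the two points for almost every $\kappa_{j-1}$. This proves the claim.

\emph{Disjointness for periodic controls.} Let $\mathcal P$ be the locally compact set of controls near our word for which the product is a nontrivial unipotent. By Baire's theorem it suffices to show, for each pair with $j\geq i+2$, that the open condition $\Sigma_i\cap\Sigma_j=\emptyset$ is dense in $\mathcal P$.

The residues of $i$ and $j$ cut the cyclic word into at most two arcs, and one of these contains a whole submersive block. So there is $j'\equiv j\pmod q$ such that the controls between $i$ and $j'$ avoid that block. Normalize $g_i=1$, and write $\Sigma_j=p_i^k\Sigma_{j'}$, where $p_i$ is the period of the chain. If $k=0$, make the controls between $i$ and $j$ generic, and use the block to restore the period. If $k\neq0$, use the block to replace $p_i$ by a generic nearby unipotent. We may take its fixed point $\infty$ outside $\Sigma_i\cup\Sigma_{j'}$. It is then a translation of $\RR^{n-1}$, and we need $k$ times its vector to avoid $\Sigma_i-\Sigma_{j'}$. This set has dimension at most $4<n-1$.
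\end{proof}

From now on we use half-space coordinates in which $p(\xi)=\xi+\nu$, with $|\nu|=1$. By (3), no $\Sigma_j$ contains $\infty$.

\subsection{Neighborhoods and steering}\label{steering}

Let $R$ be large. For a chain, let $U_j\subset\Pi_j$ be the union of the open ball $B(o_j,R)$ and the open $2$-neighborhoods of $\ell_j$ and $\ell_{j+1}$. At an end of a finite chain only one line is used. Define
\[
D_j=\Sigma_j\cup\pi_j^{-1}(\Pi_j\setminus U_j),\qquad E_j=\partial\ell_j\cup g_{j-1}\{|t|\geq 2R\}.
\]
Define the larger sets $D_j^+$ and $E_j^+$ in the same way, with $R-1$, $1$, $2R-1$ in place of $R$, $2$, $2R$. By \eqref{apart}, $D_{j-1}^+\cap D_j^+=\partial\ell_j$. As $R\to\infty$, $D_j^+$ shrinks to $\Sigma_j$ and $E_j^+$ shrinks to $\partial\ell_j$. So for large $R$ the periodic chain satisfies the following conditions, with room to spare.
\begin{itemize}
\item[(C1)] $D_i^+\cap D_j^+=\emptyset$ for $|i-j|\geq2$. The $E_j^+$ are pairwise disjoint, and $E_j^+$ meets $D_i^+$ only for $i=j-1,j$.
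\item[(C2)] The two lines in $\Pi_j$ are more than $10$ apart outside $B(o_j,R-2)$. Each of $E_j^+$ and $E_{j+1}^+$ projects in $\Pi_j$ outside $B(o_j,R)$ and outside the $5$-neighborhood of the other line.
\end{itemize}
Choose a Euclidean ray in $\RR^{n-1}$, not parallel to $\nu$, which starts on $\Sigma_0$, does not meet $\Sigma_0$ again, and misses all $\Sigma_j$ with $j\geq1$. A generic ray will do. We fix $R$ so large that, in addition, the following hold. The ray misses $D_j^+$ and $E_j^+$ for $j\geq1$. The point $\infty$ projects into $B(o_0,R-1)$. The points of the ray that project outside this ball project more than $5$ away from $\ell_1$.

By Lemma \ref{periodic}(1), for $(x,g)$ near $(x_0,p)$ there are controls near $\kappa^0$, depending continuously on $(x,g)$, with $x\kappa_1\cdots x\kappa_q=g$. So a sequence of Euclidean similarities $c_i$, with every $c_i^{-1}c_{i+1}$ close to $p$, is \emph{interpolated} by a chain with $g_{iq}=c_i$.

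Fix a closed half-ball $\mathcal K$ about the origin whose interior contains the sets $D_j^+,E_j^+$ for $0\leq j\leq q$. Fix an integer $i_1$ larger than ten times its radius. If the closeness above is good enough, the sets of the $i$th block of the interpolating chain lie in $c_i\mathcal K$. Moreover, (C1) and (C2) hold among blocks whose indices differ by at most $i_1$. They then hold for the whole chain, provided that $c_i\mathcal K\cap c_{i'}\mathcal K=\emptyset$ whenever $|i-i'|>i_1$.

This applies to $c_i=p_\eta^i$, $i\geq0$, where $p_\eta(\xi)=\nu+(1-\eta)\xi$ and $\eta>0$ is small. We call this chain the \emph{cone}. It converges to $\zeta=\nu/\eta$, and it lies in the convex hull of $\mathcal K\cup\{\zeta\}$. The part of the ray in this hull is bounded independently of $\eta$. So for small $\eta$, and for $x$ near $x_0$, there is a smooth arc $\alpha_0\subset\RR^{n-1}$ with these properties:
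\begin{itemize}
\item It leaves $\zeta$ in the direction $\nu$, joins the ray, and follows the ray until its projection to $\Pi_0$ first leaves $B(o_0,3R)$.
\item It misses the sets $D_j^+,E_j^+$ $(j\geq1)$ of the cone.
\item Its projection lies in $B(o_0,R-1)$ or is more than $5$ away from $\ell_1$.
\end{itemize}
We fix such an $\eta$, and a neighborhood of $x_0$ in which all of this holds.

\section{Itineraries}\label{itineraries}

In this section we define the representations. We then show that a small change of one generator can place any finite chain among the translates of $\Pi$.

\subsection{The groups}

By Theorem \ref{agol}, applied to an arithmetic manifold defined by a quadratic form, there is a fibered closed hyperbolic $3$-manifold group $\Gamma_0<L$ containing a cocompact Fuchsian group $\Phi<L_2$. Let $\phi:\Gamma_0\to\mathbb Q$ have the fiber group as kernel. It is nonzero on $\Phi$, since otherwise $\Phi$ would have finite index in the fiber group, whose limit set is $\Sigma$. Normalize so that $\phi(\Phi)=\ZZ$, and call $\phi(\gamma)$ the \emph{level} of $\gamma$.

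Let $X_1,\dots,X_{\dim K}$ be an orthonormal basis of $\mathfrak k$. We choose \emph{letters} in $\Phi$:
\[
u,\ v,\ w,\ d_1,\ d_2,\ r_i^\pm\ (1\leq i\leq\dim K)\ \text{ of level }4,\qquad y\ \text{ of level }1,\qquad z\ \text{ of level }3.
\]
To do so, assign to the letters $g$ pairwise distinct points $\xi_g^\pm$ of the circle at infinity of $\Phi$. Let $\xi_u^\pm$ be the ends of $\ell$, and let $\xi_y^-$ and $\xi_z^+$ be the backward and forward ends of $h\ell$. We can choose $g$ of the required level with $g^{\pm1}o$ as close to $\xi_g^\pm$ as we like. Indeed, take $g=k^jg'$, where $g'$ has that level, $j$ is large, and $k\in\Phi\cap\ker\phi$ has fixed points near $\xi_g^+$ and $g'\xi_g^-$. Such $k$ exist because a nontrivial normal subgroup of $\Phi$ has the whole circle as limit set. After a small conjugation in $L_2$ we may assume that $u=T_\lambda$, for some $\lambda>0$.

When the approximations are good, the letters freely generate a convex cocompact group $Q$. A reduced bi-infinite path in its Cayley tree gives a broken geodesic through points of $Qo$, whose segments are long and whose angles are bounded below. This broken geodesic lies within a distance $\delta_0$ of a geodesic line, where $\delta_0$ depends only on the points $\xi_g^\pm$. Put $R_1=5R+\delta_0$. By improving the approximations we arrange the following.
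\begin{itemize}
\item[(Q1)] Two such lines with no common vertex are more than $3R_1$ apart. So are two distinct vertices, and so are a line and a vertex not on it.
\item[(Q2)] A line that enters the vertex $1$ by $y$ and leaves it by $z$ is so close to $h\ell$ that (C2) applies to it and $\ell$. In particular, the line $\cdots vvy\,|\,zvv\cdots$ is $\beta_*\ell$, for some $\beta_*\in L_2$ such that $x=\sigma\beta_*$ lies in the neighborhood fixed in Section \ref{steering}.
\end{itemize}
This fixes $x$. Only finitely many double cosets of $Q$ in $\Gamma_0$ move the convex hull of $Qo$ to within $3R_1$ of itself. So Theorem \ref{agol} gives a finite index subgroup $\Gamma<\Gamma_0$ that contains $Q$, retracts onto $Q$, and satisfies:
\begin{itemize}
\item[(Q3)] Each element of $\Gamma\setminus Q$ moves the convex hull of $Qo$ more than $3R_1$ off itself.
\end{itemize}
Put
\[
A=\Gamma\cap\ker\phi,\qquad X=\Pi/A,\qquad H=A*\langle s\rangle .
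\]
Then $A$ is a closed surface group with limit set $\Sigma$, and $X$ is an infinite cyclic cover of a closed manifold.

Define $\chi_\tau:Q\to K$ as follows. The letters $d_1,d_2$ go to two fixed elements that generate a dense subgroup. We set
\[
\chi_\tau(r_i^+)=\exp(\tau X_i),\qquad \chi_\tau(r_i^-)=\exp(-\sqrt2\,\tau X_i),
\]
and the other letters go to $1$. Extend $\chi_\tau$ to $\Gamma$ by the retraction. Put $\Delta_\tau(\gamma)=\chi_\tau(\gamma)\chi_0(\gamma)^{-1}$. The \emph{drift} of $\gamma$ is the maximum of $\dist(\Delta_\tau(\gamma),1)$ over $\tau\in[0,\eps]$. The small number $\eps$ will be fixed in Section \ref{model}.

\begin{definition}
An \emph{itinerary} is a reduced bi-infinite path in the Cayley tree of $Q$ such that:
\begin{enumerate}
\item Outside a finite part, it reads $\cdots vvv\cdots$ through vertices of level $\equiv1\pmod 4$.
\item Distinct vertices have distinct levels.
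\item Each vertex of level $\equiv0\pmod4$ is entered by $y$ and left by $z$. Such a vertex is called a \emph{pass}.
\item All vertices have drift at most $10\eps$, and those in the positive tail have drift at most $2\eps$.
\end{enumerate}
We denote by $b$ both the itinerary and its line, which comes with a parametrization $b(t)=\beta T_to$, $\beta\in L_2$. The associated representations of $H$ are
\[
\rho_\tau(\gamma)=\gamma\chi_\tau(\gamma)\quad(\gamma\in A),\qquad \rho_\tau(s)=\beta\sigma .
\]
\end{definition}

Note that $\rho_\tau(s)\Pi\cap\Pi=b=\rho_\tau(s)\ell$. The line $\ell$ has exactly one vertex at each level in $4\ZZ$. By (Q1) and (Q3), the $A$-translates of $\ell$ and $b$ are more than $3R_1$ apart, with one kind of exception. At a pass $\gamma$ of level $4k$, the line $b$ comes close to $\gamma\ell=(\gamma u^{-k})\ell$, in the position described in (Q2). The same then happens at the $A$-translates of this pair.

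\subsection{Words that adjust holonomy and length}

\begin{lemma}\label{control}
Let $\gamma\in Q$ have drift at most $2\eps$. Let $f:[0,\eps]\to K$ be continuous, with $\dist(f(\tau),f(0))\leq\eps$. There are positive words $W$ in the letters $d_1,d_2,r_i^\pm$ such that $\chi_\tau(\gamma W)$ is uniformly as close to $f(\tau)$ as we like, and $\gamma W'$ has drift at most $10\eps$ for every prefix $W'$ of $W$.
\end{lemma}

\begin{proof}
Positive words in $d_1,d_2$ have dense image in $K$, and appending them does not change the drift. So we may assume that $\chi_0(\gamma)$ is close to $f(0)$. It remains to approximate
\[
\exp Z(\tau)=\chi_\tau(\gamma)^{-1}f(\tau)f(0)^{-1}\chi_0(\gamma),\qquad Z(0)=0,\quad |Z|\leq3\eps,
\]
by words in the $r_i^\pm$.

Let $\mathfrak a$ be the set of continuous maps $Z:[0,\eps]\to\mathfrak k$ with the following property. For all $t\in\RR$ and $\delta>0$, some positive word in the $r_i^\pm$ is uniformly within $\delta$ of $\exp tZ$, and each of its prefixes is uniformly within $3\eps+\delta$ of $\exp t'Z$ for some $t'$ between $0$ and $t$.

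The map $\tau X_i$ lies in $\mathfrak a$. Indeed, $t$ can be approximated by sums of the numbers $1$ and $-\sqrt2$ whose partial sums stay within $\sqrt2$ of the interval from $0$ to $t$. The set $\mathfrak a$ is closed under scalar multiples and uniform limits. It is also closed under sums and brackets. To see this, use the Trotter formulas, which approximate $\exp t(Z+Z')$ and $\exp t[Z,Z']$ by products of many small factors of the form $\exp t_1Z$ and $\exp t_2Z'$. The partial products follow the corresponding one-parameter subgroup. Replace each factor by a word, with very small error. Since the metric is bi-invariant, the allowance $3\eps$ is needed only for the factor currently being read.

As $[\mathfrak k,\mathfrak k]=\mathfrak k$, we get $\tau^k\mathfrak k\subset\mathfrak a$ for all $k\geq1$. By the Weierstrass theorem, $\mathfrak a$ contains every $Z$ with $Z(0)=0$. The drift of a prefix is at most $2\eps+3\eps+3\eps+\delta$.
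\end{proof}

Let $W$ be a positive word of length $|W|$ in $v$ and $w$. Substitute it for $v^{|W|}$ in the middle of a long run of $v$'s. This changes neither the levels nor the values of $\chi_\tau$. Write $\Phi$ as a subgroup of $PSL_2(\RR)$ with $v=\mathrm{diag}(e^{l/2},e^{-l/2})$. The substitution changes the distance between the ends of the run by $\vartheta(W)+o(1)$, where $\vartheta(W)=2\log|W_{11}|-|W|l$.

\begin{lemma}\label{timing}
The numbers $\vartheta(W)$ are dense in $\RR/\lambda\ZZ$.
\end{lemma}

\begin{proof}
We have $\vartheta(Wv^kW')\to\vartheta(W)+\vartheta(W')$ as $k\to\infty$. So the closure of these numbers is a closed subsemigroup of the circle, hence a subgroup. It is infinite, since
\[
\vartheta(wv^kw)-2\vartheta(w)=2\log\bigl|1+w_{12}w_{21}w_{11}^{-2}e^{-kl}\bigr|
\]
is nonzero and tends to $0$. Here the entries of $w$ are nonzero because $w$ takes no fixed point of $v$ to a fixed point of $v$.
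\end{proof}

\subsection{Realizing a chain}

Let $b$ be an itinerary. Let $\gamma_*=y^3v^j$, with level far above every vertex of $b$ outside its positive tail. Let $b_*$ be the line $\cdots v^{-1}v^{-1}y\,|\,vv\cdots$, with the bar at $\gamma_*$. It descends through levels $\equiv2$ and ascends through levels $\equiv3\pmod4$. So it is more than $3R_1$ away from all $A$-translates of $\ell$ and $b$, and from its own other translates. Choose $g_0\in L_2$ with $g_0\ell=b_*$ as oriented lines, and with $g_0o$ within $\delta_0$ of $\gamma_*o$.

\begin{proposition}\label{realize}
Let $\kappa_1,\dots,\kappa_{J-1}:[0,\eps]\to K$ be continuous, with $\dist(\kappa_j(\tau),\kappa_j(0))\leq\eps$. Put $g_0(\tau)=g_0$ and $g_j(\tau)=g_{j-1}(\tau)x\kappa_j(\tau)$. Then there is a sequence of itineraries $b^k$, with times $t_j=n_j\lambda\in\lambda\ZZ$ $(1\leq j\leq J)$, vertices $\gamma_1,\dots,\gamma_J$, and elements $h_0,\dots,h_{J-1}\in H$, all depending on $k$, such that the following hold.
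\begin{enumerate}
\item $b^k$ agrees with $b$ on longer and longer initial parts, and $\beta^k\to\beta$. On compact subsets of $X$, the image of $b^k$ converges to the union of the images of $b$ and $b_*$.
\item $t_1\to\infty$ and $t_{j+1}-t_j\to\infty$. The vertex $\gamma_1$ has the level of $\gamma_*$. The new passes are $\gamma_2,\dots,\gamma_J$, of levels $4n_1,\dots,4n_{J-1}$. The point $b^k(t_j)$ is near $\gamma_jo$.
\item $\chi_\tau(\gamma_1)\to1$, and $\chi_\tau(\gamma_{j+1})\to\kappa_j(\tau)^{-1}$ for $j\geq1$.
\item $h_0\in A$, $h_j\in h_{j-1}sA$, and $\rho^k_\tau(h_j)\beta^kT_{t_{j+1}}\to g_j(\tau)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Follow the positive tail of $b$ to a very high level. Turn by $y$, descend by $v^{-1}$, and turn by $y$ again, arriving at a vertex $\gamma_1$ with the level of $\gamma_*$. From there on, ascend by $v$. We have $\gamma_1^{-1}\beta^kT_t\approx\gamma_*^{-1}g_0$ at some large time $t$.

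In the middle of the long run before the first turn, make two substitutions, far from each other. The first uses a word from Lemma \ref{control}, and makes $\chi_\tau(\gamma_1)$ close to $1$. The second uses a word from Lemma \ref{timing}, and makes $t$ close to a multiple $t_1=n_1\lambda$. Each word replaces the same number of $v$'s, so the levels are unchanged.

Suppose that $\gamma_j$ and $n_j$ have been defined, with $j<J$. Ascend by $v$ to level $4n_j-1$, and read $yz$, passing through a vertex $\gamma_{j+1}$ of level $4n_j$. In the run before it, make two substitutions in the same way. They give
\[
\chi_\tau(\gamma_{j+1})\approx\kappa_j(\tau)^{-1},\qquad \gamma_{j+1}^{-1}\beta^kT_{t_{j+1}}\approx\beta_*,\qquad t_{j+1}=n_{j+1}\lambda .
\]
After $\gamma_J$, ascend until all levels visited so far are exceeded. Then read $zz$, and continue with $v$ forever. The result is an itinerary.

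For a given accuracy, the substituted words can be taken from a finite list. As the first turn is made later, all the runs become arbitrarily long: $n_1\to\infty$, and a long run before $\gamma_{j+1}$ makes $n_{j+1}-n_j$ large. The effect of later choices on the earlier approximations then tends to zero. This gives (1), (2) and (3).

Put $h_0=\gamma_*\gamma_1^{-1}$ and $h_j=h_{j-1}\,s\,u^{n_j}\gamma_{j+1}^{-1}$. Both $h_0$ and $u^{n_j}\gamma_{j+1}^{-1}$ have level $0$, so they lie in $A$. Write $g_j^k=\rho^k_\tau(h_j)\beta^kT_{t_{j+1}}$. Then $g_0^k\to g_0$. Since $u^{n_j}=T_{t_j}$ commutes with $\sigma$, and $K$ commutes with $L$, we have
\[
g_j^k=g_{j-1}^k\,\sigma\,\bigl(\gamma_{j+1}^{-1}\beta^kT_{t_{j+1}}\bigr)\,\chi_\tau(\gamma_{j+1})^{-1}.
\]
The product of the factors after $g_{j-1}^k$ tends to $x\kappa_j(\tau)$, which proves (4).
\end{proof}

\section{Construction of the Kleinian groups}\label{construction}

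\subsection{The model of an itinerary}\label{model}

Let $b$ be an itinerary. The manifold $Y=(\Hb\setminus\Sigma)/\rho_0(A)$ is a bundle of closed balls over $X$, and we denote its projection by $\pi$ as well. Remove from $Y$ the preimages of the open $2$-neighborhoods of $\ell$ and $b$ in $X$. Glue in the neck $V$, attaching the face $d=2$ along $b$ by $\beta$, and the face $d'=2$ along $\ell$ by $\sigma$.

The two tubes are embedded and disjoint except near the finitely many passes, where we leave the gluing undefined. Elsewhere we get a manifold, which we call the \emph{model}. The two attaching maps differ by $\rho_0(s)$, so the model has a natural $H$-cover with a developing map $F_0$ for $\rho_0$.

We next define developing maps for the $\rho_\tau$. Fix a smooth compactly supported function $\psi\geq0$ on $\Pi$, with $\sum_{\gamma\in\Gamma}\psi\circ\gamma^{-1}=1$ and $\psi=1$ on $B(o,R_1)$. For each $A$-translate $\ell'$ of $\ell$ or $b$, let $\psi_{\ell'}$ be a fixed smooth function of the distance to $\ell'$, with values in $[0,1]$, equal to $1$ up to distance $3$ and to $0$ from distance $4$. Let $\omega_\tau:\Pi\to K$ be the Riemannian center of mass of the elements $\Delta_\tau(\gamma)$, taken with the weights
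\[
\psi_{\gamma\ell}+\psi_{\gamma b}\quad(\gamma\in A)\qquad\text{and}\qquad(\psi\circ\gamma^{-1})\prod_{\ell'}(1-\psi_{\ell'})\quad(\gamma\in\Gamma).
\]
The total weight is at least $1$.

At any point, the elements with nonzero weight are within $C\eps$ of each other, where $C$ does not depend on $\eps$ or $b$. This follows from the bound on drift and the identity
\[
\Delta_\tau(\gamma\gamma')=\chi_\tau(\gamma)\Delta_\tau(\gamma')\chi_0(\gamma)^{-1},
\]
because every point of a line is a bounded distance from one of its vertices. So for small $\eps$ the map $\omega_\tau$ is defined, and its derivative is $O(\eps)$, uniformly in $b$. The same identity shows that
\[
F_\tau(\xi)=\omega_\tau(\pi\xi)\,\xi
\]
conjugates $\rho_0|A$ to $\rho_\tau|A$. Away from the passes it is the identity over the $3$-neighborhoods of $\ell$ and $b$. So it extends by the identity over the neck, and gives a developing map of the model for $\rho_\tau$.

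In the product description of $\Hb\setminus\Sigma$, the map $F_\tau$ rotates the fibers by a slowly varying rotation. It is therefore $(1+O(\eps))$-bi-Lipschitz, both for the product metric and for the hyperbolic metric. We now fix $\eps$ so small that its dilatation on the boundary is at most some $\mu'<\mu$, for all itineraries. We also require that $\operatorname{tr}\exp(\tau X_1)$ be strictly decreasing on $[0,\eps]$.

\begin{definition}
A \emph{completion} of $b$ is a connected manifold $N$, with an $H$-cover $\hat N$ and a family of developing maps $F_\tau$ for $\rho_\tau$, such that:
\begin{enumerate}
\item $N$ is obtained from the model by deleting a bounded set, which includes the region where the gluing is undefined, and gluing in a compact set. Outside a compact set the maps $F_\tau$ are those of the model.
\item $\partial N$ is connected.
\item On $\partial\hat N$, the dilatation of $F_\tau$ relative to $F_0$ is less than $\mu$.
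\end{enumerate}
\end{definition}

For example, the itinerary with vertices $yv^j$, $j\in\ZZ$, has no passes, and its model is a completion.

\begin{lemma}\label{complete}
If $b$ has a completion, then every $\rho_\tau$ is discrete and faithful. The map $F_0$ identifies $\hat N$ with $\HH^n\cup\Omega$, where $\Omega\subset S^{n-1}$ is open and has full measure. There is a $\mu$-quasiconformal map $f_\tau$ that conjugates $\rho_0$ to $\rho_\tau$ and fixes $\Sigma$ pointwise.
\end{lemma}

\begin{proof}
Up to the action of $G$, the local geometry of the model comes from two compact spaces, namely $(\Hb\setminus\Sigma)/L$ and $V/\{T_t\}$. The rest of $N$ is compact. So the interior of $N$ is complete, and each of its points is within a bounded distance of an embedded half-space whose ideal boundary lies in $\partial N$.

The loops in the negative end of $Y$, together with a loop through the neck, generate $H$. Hence $\hat N$ is connected. On the interior, $F_0$ is a covering map onto $\HH^n$, and thus an isometry. So $\rho_0$ is discrete and faithful. Since $F_0$ is a local homeomorphism at the boundary, it is injective there as well, with open image $\Omega$. The half-spaces show that $S^{n-1}\setminus\Omega$ has no Lebesgue density point, so it has measure zero.

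The map $F_\tau F_0^{-1}$ is uniformly locally bi-Lipschitz on $\HH^n$. We have seen this in the model, and on the compact part it holds because the map is an immersion up to the boundary. So it is a bi-Lipschitz homeomorphism of $\HH^n$. Its boundary map $f_\tau$ is quasiconformal, and conjugates $\rho_0$ to $\rho_\tau$. The dilatation of $f_\tau$ is less than $\mu$ on $\Omega$, and hence almost everywhere. Finally, $\rho_0(\gamma)$ and $\rho_\tau(\gamma)$ have the same attracting point for $1\neq\gamma\in A$, and these points are dense in $\Sigma$.
\end{proof}

\subsection{Enlarging the limit set}

The following proposition is the inductive step.

\begin{proposition}\label{step}
Suppose that $b$ has a completion, and let $O\subset S^{n-1}$ be a nonempty open set. Then there is an itinerary $b'$ with a completion, such that $\beta'$ is as close to $\beta$ as we like, and $\rho'_0(g)\Sigma\subset O$ for some $g\in H$.
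\end{proposition}

\begin{proof}
\emph{Step 1: an arc.} Choose a point of $O\cap\Omega$, and call its image in $\partial N$ the \emph{target}. Choose $\gamma_*$, $b_*$ and $g_0$ as in Proposition \ref{realize}, and put $o_0=g_0o$. Let $\mathcal T$ be the preimage in $Y$ of the union of the closed ball of radius $3R$ about $o_0$ and the closed $5$-neighborhood of $b_*$. We take $\gamma_*$ so high that $\mathcal T$ lies in the model part of $N$ and misses the target. Over $B(o_0,4R)$ we have $\omega_\tau=\Delta_\tau(\gamma_*)=1$.

Transport the half-space coordinates of Section \ref{chains} by $g_0$, and regard $F_\tau$ as a map of $\HH^n\cup\Omega$. It is injective, and it is the identity over $B(o_0,4R)$. In particular it fixes $\infty$.

The arc $\alpha_0$ of Section \ref{steering} lies in $\mathcal T$ and ends on its frontier. This frontier meets $\partial N$ in a connected set, an $S^{m-1}$-bundle over an annulus. So $\partial N\setminus\mathcal T$ is connected. Extend $\alpha_0$ to a smooth embedded arc $\alpha\subset\partial N$ which ends at the target and does not return to $\mathcal T$. Also extend it slightly backwards from $\zeta$, along the line $\RR\nu$. We use the same name for its lift to $\RR^{n-1}$, parametrized by arc length.

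By Lemma \ref{straighten}, applied equivariantly to a slightly longer arc, we may assume that $DF_\tau$ is a similarity at every point of $\alpha$. The modification has compact support disjoint from $\mathcal T$, and it does not change $F_0$.

\emph{Step 2: a chain along the arc.} Take a large integer $i_0$, and put $\delta=(1-\eta)^{i_0}$. For $i\leq i_0$ let $c_i(\tau)=p_\eta^i$. Then $c_{i_0}$ has scale $\delta$, and takes the origin to a point $\alpha(a_{i_0})$ just before $\zeta$. Choose smoothly varying rotations $\Theta(a)$ with $\Theta(a)\nu=\alpha'(a)$, equal to $1$ on the initial straight part. For $i\geq i_0$ put $a_i=a_{i_0}+(i-i_0)\delta$, and define
\[
c_i(\tau)(\xi)=F_\tau(\alpha(a_i))+\delta\,DF_\tau(\alpha(a_i))\,\Theta(a_i)\,\xi .
\]
Let $I$ be the last index for which $\alpha(a_i)$ is defined. The $c_i(\tau)$ are similarities. As $i_0\to\infty$, we have, uniformly in $\tau$ and $i\geq i_0$,
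\begin{equation}\label{close}
c_i(\tau)^{-1}c_{i+1}(\tau)\to p,\qquad c_i(\tau)^{-1}F_\tau\,c_i(0)\to\mathrm{id}\quad\text{in }C^1(\mathcal K).
\end{equation}

Interpolate these similarities by chains $g_j(\tau)$, $0\leq j\leq J=qI$. The controls $\kappa_j(\tau)$ are continuous in $\tau$. They are constant in $\tau$ in the cone part, and in all cases
\begin{equation}\label{small}
\max_{j,\tau}\dist(\kappa_j(\tau),\kappa_j(0))\to0\qquad\text{as }i_0\to\infty .
\end{equation}

Consider the chain for $\tau=0$. Let $S$ be the closure of $\Hb\setminus(D_0\cup E_1)$, a compact set over $B(o_0,3R)$. The arc $\alpha$ is embedded, and beyond $\zeta$ it avoids the sets of the cone. So for large $i_0$ the sets $D_j^+$ and $E_j^+$ with $j\geq1$ satisfy (C1) and (C2). The union of the sets
\begin{equation}\label{sets}
D_j^+\setminus\operatorname{int}E_1\quad(j\geq1),\qquad E_j^+\quad(j\geq2)
\end{equation}
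embeds in $N$. Those of the cone part lie in $S$, by (C1) and \eqref{apart}. The others lie within $O(\delta)$ of $\alpha$. We fix $i_0$ large enough for this, for Proposition \ref{realize} to apply, and for Steps 5 and 6 below.

\emph{Step 3: changing the itinerary.} Apply Proposition \ref{realize} to the controls $\kappa_j(\tau)$, and take $k$ large. Put $h_J=h_{J-1}s$. From now on, the sheets, the lines and the sets $U_j,D_j,E_j,S$ refer to the frames $\rho_0^k(h_j)\beta^kT_{t_{j+1}}$ for $j<J$, with the last of these multiplied by $x$ for $j=J$. These frames converge to those of Step 2, so the properties obtained there persist. We have $\Pi_j=\rho_0^k(h_j)\Pi$, and $\rho_0^k(h_j)^{-1}$ takes $\ell_j$ to an $A$-translate of $\ell$ and $\ell_{j+1}$ to $b^k$.

Let $B_j\subset X$ be the image of $\rho_0^k(h_j)^{-1}B(o_j,R)$. These balls are embedded and far apart. The ball $B_0$ meets only $b^k$, near time $t_1$. The ball $B_J$ meets only $\ell$, near time $t_J$. For $0<j<J$, the ball $B_j$ surrounds a new pass, and meets $\ell$ near time $t_j$ and $b^k$ near time $t_{j+1}$. From the model of $b^k$, delete all the sets $\pi^{-1}(B_j)$ and the parts $|t-t_j|<2R$ of the neck. Then glue $S$ back in at $B_0$.

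Choose a compact set $E\subset N\setminus\mathcal T$ whose interior contains the part where $N$ or $F_\tau$ differs from the model. By Proposition \ref{realize}(1), near the frontier of $E$ the model of $b^k$ and its developing maps converge to those of $b$. Using identifications that converge to the identity, we can therefore replace the corresponding bounded part of the model of $b^k$ by $E$. Lemma \ref{holonomy} extends the developing maps over $E$.

Call the resulting space $N^k$, and its developing maps $F_\tau^k$. It still has free faces at the places just deleted. On $S$ and near $\alpha$, the pair $(N^k,F_\tau^k)$ converges to $(N,F_\tau)$. On $S$ this uses $\chi_\tau(\gamma_1)\to1$. In particular the sets \eqref{sets} embed in $N^k$, in the coordinates given by $F_0^k$. The dilatation of $F_\tau^k$ relative to $F_0^k$ is still less than $\mu$.

\emph{Step 4: inserting the chain.} Delete from $N^k$ the relative interior of the union of the sets $D_j\setminus\operatorname{int}E_1$ $(j\geq1)$ and $E_j$ $(j\geq2)$. By (C1), (C2) and \eqref{apart}, this creates faces of two kinds.
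\begin{itemize}
\item For $j\geq1$, there is the part of $\pi_j^{-1}(\partial U_j)$ outside the interiors of $E_j$ and $E_{j+1}$. The map $\rho_0^k(h_j)^{-1}$ identifies it with the free face of the $Y$-part of the model at $B_j$.
\item For $j\geq2$, there are the two cross-sections $|t|=2R$ of the neck between $\Pi_{j-1}$ and $\Pi_j$. These are identified with the free cross-sections of $V$ at times $t_j\pm2R$. For $j=1$ the corresponding cross-sections are already attached to $S$.
\end{itemize}
Glue these compact faces in pairs. Near each glued point, including the corners, the $Y$-part fills the side that belonged to $D_j$, and the neck fills the side that belonged to $E_j$. So the result is locally the original neighborhood in $\Hb$. We obtain a manifold $N'$ with no free faces. Since $h_j\in h_{j-1}sA$, the $H$-covers fit together at the corners, and $N'$ has a developing map $F_0'$ for $\rho_0^k$.

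\emph{Step 5: the other developing maps.} We must reconcile $F_\tau^k$ with the maps of the model across the glued faces. Consider the collars formed by the undeleted parts of the sets \eqref{sets}. The maps of the model extend over them. On the collar in $D_j^+$ the extension is
\[
\xi\mapsto\rho_\tau^k(h_j)\,\omega_\tau(\pi\xi')\,\xi',\qquad \xi'=\rho_0^k(h_j)^{-1}\xi,
\]
where $\omega_\tau$ is the map defined for $b^k$. On the collar in $E_j^+$ it is the M\"obius map $\rho_\tau^k(h_{j-1})\rho_0^k(h_{j-1})^{-1}$. By (C2) these agree where the collars overlap. Near the cross-sections for $j=1$, they also agree with $F_\tau^k$.

For $0<j<J$, on the ball of radius $3R$ about $\rho_0^k(h_j)^{-1}o_j$, the map $\omega_\tau$ is a center of mass of just the two elements $1$ and $\Delta_\tau(\gamma_{j+1})$. For $j=J$ it is constant there. By \eqref{small} and Proposition \ref{realize}(3) and (4), the collar maps of the $i$th block therefore become $C^1$-close to the identity after composition with $c_i(0)$ on the right and $c_i(\tau)^{-1}$ on the left. The same is true of $F_\tau^k$ on these collars. This follows from \eqref{close} for $i\geq i_0$, and for $i<i_0$ it holds because $F_\tau$ is the identity on $S$. All these errors are as small as we like, if first $i_0$ and then $k$ are taken large.

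Take the affine combination of the collar maps and $F_\tau^k$ in half-space coordinates, using a cutoff function that equals $1$ near the glued faces and is supported in the collars. The cutoff can be made from fixed functions of the projections $\pi_j$ and of the times. So, in the frames $c_i(0)$, its derivative is bounded independently of $i$, $i_0$ and $k$. The combination is thus $C^1$-close to the identity in the same frames. It is an immersion that preserves boundary and interior, and its dilatation is less than $\mu$. For $\tau=0$ both maps being combined are the identity. Extending equivariantly, we get a family of developing maps $F_\tau'$ on $N'$.

\emph{Step 6: conclusion.} Conditions (1) and (3) of a completion hold by construction. For (2), note that the boundary of the $Y$-part above a fixed high level, with the tubes and balls removed, is connected. For large $k$ it contains the ideal boundaries of the faces at $B_1,\dots,B_J$. Inside $\partial N'$, it is also joined to the necks and to the frontier of the new tube along $b_*$. Hence the frontier of every set that we removed from $\partial N$ is joined to it. Since $\partial N$ is connected, so is $\partial N'$. Thus $N'$ is a completion of $b'=b^k$.

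The lifted arc $\alpha$ ends in $\rho_0(g')O$ for some $g'\in H$. The sphere $\Sigma_J=\rho_0^k(h_J)\Sigma$ lies within $O(\delta)$ of this endpoint. So $\rho_0^k(g'^{-1}h_J)\Sigma\subset O$ when $i_0$ and $k$ are large. Finally, $\beta^k\to\beta$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $O_1,O_2,\dots$ be a basis of nonempty open sets of $S^{n-1}$. Start with the itinerary $(yv^j)$, and apply Proposition \ref{step} to $O_1,O_2,\dots$ in turn. We get itineraries with completions, their frames $\beta_i$, and elements $g_i\in H$. The representation $\rho_0$ depends only on $\beta$, and for fixed $g_i$ the condition $\rho_0(g_i)\Sigma\subset O_i$ is open in $\beta$. So, by taking the successive changes small enough, we can make the $\beta_i$ converge to an element $\beta\in L_2$ that satisfies all these conditions. Define
\[
\rho_\tau(\gamma)=\gamma\chi_\tau(\gamma)\quad(\gamma\in A),\qquad\rho_\tau(s)=\beta\sigma .
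\]
These representations are real analytic in $\tau$.

By Lemma \ref{complete} and Section \ref{limits}, each $\rho_\tau$ is discrete and faithful. The conjugacies of Lemma \ref{complete} fix $\Sigma$ pointwise, so they subconverge to a $\mu$-quasiconformal conjugacy $f_\tau$ from $\rho_0$ to $\rho_\tau$. The limit set of $\rho_0(H)$ contains every sphere $\rho_0(g_i)\Sigma$. It is therefore dense, and so equals $S^{n-1}$. Applying $f_\tau$, we see that the same is true for $\rho_\tau(H)$.

The element $\gamma=r_1^+v^{-1}$ lies in $A$, and $\chi_\tau(\gamma)=\exp(\tau X_1)$. So the trace of $\rho_\tau(\gamma)$ is strictly decreasing in $\tau$, and no two of the representations are conjugate. \qed

\section{Nonisometric manifolds and invariant conformal structures}\label{corollaries}

\begin{proof}[Proof of Corollary \ref{manifolds}]
The barycentric extension of Douady and Earle is conformally natural. If the dilatation of the boundary map is close enough to $1$, the extension is a $\sqrt C$-bi-Lipschitz homeomorphism of $\HH^n$ (\cite[Theorem 5]{DE}). Choose $\mu$ accordingly in Theorem \ref{main}. Then the manifolds $\HH^n/\rho_\tau(H)$ are pairwise $C$-bi-Lipschitz homeomorphic, and each equals its convex core.

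A countable group has only countably many traces, while the traces of $\rho_\tau(r_1^+v^{-1})$ are distinct. So each isometry class occurs for only countably many $\tau$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{structure}]
For $\tau>0$, pull back the standard conformal structure by $f_\tau$. The result is bounded, measurable and $\rho_0(H)$-invariant. If it were standard almost everywhere, then $f_\tau$ would be $1$-quasiconformal, and so a M\"obius transformation. This contradicts Theorem \ref{main}(3).
\end{proof}

\section{Further questions}\label{questions}

The assumption $n\geq6$ makes $\mathfrak k$ perfect, which we used in Lemma \ref{control}, and it gives the room needed in Lemma \ref{periodic}. In $\HH^4$, two $3$-planes cannot even meet in just a line.

\begin{question}
Are finitely generated Kleinian groups of the first kind quasiconformally rigid in $\HH^4$ and in $\HH^5$?
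\end{question}

By the theorems of Sullivan and McMullen recalled in the introduction, our groups do not act conservatively on the sphere, and their quotients contain arbitrarily large embedded balls. Nothing in the construction forces them to lie in a lattice, and they split as free products. This leaves two natural questions.

\begin{question}
Can a finitely generated subgroup of a lattice be of the first kind without being quasiconformally rigid?
\end{question}

\begin{question}
Is there a nonrigid Kleinian group of the first kind that is isomorphic to a closed surface group?
\end{question}

\end{document}
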